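\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\sfo}{\mathrm{sf}}
\newcommand{\mst}{\mathrm{mst}}

\title{The Integrality Gap of Steiner Network with Edge Duplication\\ Tends to 1 as the Requirements Grow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Steiner network problem asks for a cheapest network in which every pair of vertices is joined by a prescribed number of edge-disjoint paths. We study its classical version in which an edge may be bought several times. For general requirements, the best known approximation factor has been $2$ since the work of Jain. Factors close to $1$ are known when all pairs have the same large requirement.

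We show that uniformity is not needed. If every nonzero requirement is at least $k$, then the cut relaxation has integrality gap $1+O((\log k/k)^{1/4})$, and a deterministic polynomial-time algorithm attains this bound. The bound depends neither on the size of the graph nor on the largest requirement, so it is below $2$ once $k$ exceeds an absolute constant. It follows from a general rounding theorem: every fractional graph can be rounded to an integral multigraph, at $1+\eps$ times the cost, so that the connectivity of each pair drops by at most an additive $O(\eps^{-3}\log(1/\eps))$.
\end{abstract}

\section{Introduction}

An instance of the Steiner network problem consists of an undirected graph $G=(V,E)$, costs $c:E\to\mathbb{R}_{\ge0}$, and an integer requirement $r(u,v)\ge 0$ for every pair of vertices. We seek a cheapest multiset of edges that contains $r(u,v)$ edge-disjoint $u$-$v$ paths for all $u,v$. Unless stated otherwise, we allow \emph{edge duplication}: an edge can be bought any number of times, and every copy is paid for. This is the model of Agrawal, Klein, and Ravi~\cite{AKR95} and of Goemans and Bertsimas~\cite{GB93}. Steiner tree and Steiner forest are the cases with requirements in $\{0,1\}$.

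\paragraph{Existing Approximation Algorithms.}
The first guarantees were logarithmic in the largest requirement~\cite{AKR95,GB93,GGPSTW94}. Jain~\cite{Jain01} then obtained the factor $2$, with or without duplication, by iterative rounding of the cut relaxation
\begin{equation}\label{eq:cut}\tag{CUT}
\min\Bigl\{\sum_{e\in E}c(e)x_e \ :\ x\ge 0,\ \ x(\delta(U))\ge \max_{u\in U,\,v\notin U} r(u,v)\ \text{ for all }\emptyset\ne U\subsetneq V\Bigr\}.
\end{equation}
Here $\delta(U)$ is the set of edges with exactly one endpoint in $U$. We write $\lp$ for the value of~\eqref{eq:cut}. Byrka, Grandoni, and Traub~\cite{BGT24}, in their work on the bidirected cut relaxation, point to beating the factor $2$ for relevant classes of Steiner network instances as an important open problem. Progress has come one requirement pattern at a time, for instance for Steiner forest~\cite{AGHJM25,GT25}.

\paragraph{Large Requirements.}
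If $r(u,v)=k$ for all pairs, the problem gets easier as $k$ grows. Random sampling gives the factor $1+O(\sqrt{\log n/k})$, where $n=|V|$~\cite{Karger99}. Pritchard~\cite{Pritchard10} conjectured that $1+O(1/k)$ is possible. Karlin, Klein, Oveis Gharan, and Zhang~\cite{KKOZ22} removed the dependence on $n$ and reached $1+O(1/\sqrt k)$. Hershkowitz, Klein, and Zenklusen~\cite{HKZ24} proved the conjecture and showed that this rate is best possible unless $\mathrm{P}=\mathrm{NP}$.

These proofs use that all cuts have the same requirement. With general requirements, a fractional solution may have tiny cuts and may route a large demand over many long paths of tiny capacity. Its tight cuts may also be far larger than its minimum cut. This leaves the following question.

\begin{center}
Does the integrality gap of \eqref{eq:cut} tend to $1$ whenever all nonzero requirements are large?
\end{center}

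\noindent We prove that it does.

\begin{theorem}\label{thm:main}
Let $k\ge2$. On instances in which every nonzero requirement is at least $k$, a deterministic polynomial-time algorithm finds a solution of cost at most
$\bigl(1+O\bigl((\log k/k)^{1/4}\bigr)\bigr)\cdot\lp$.
\end{theorem}

To our knowledge, this is the first guarantee below $2$ that places no restriction on the graph, on the costs, or on which pairs have which requirement, beyond a constant lower bound on the nonzero values.

Theorem~\ref{thm:main} comes from a rounding theorem that does not mention requirements. For $x\in\mathbb{R}_{\ge0}^E$, let $\lambda_x(u,v)$ be the value of a minimum $u$-$v$ cut with capacities $x$, and let $c(x)=\sum_e c(e)x_e$.

\begin{theorem}\label{thm:round}
For every $\eps\in(0,\frac12]$ there is an integer $C=O(\eps^{-3}\log(1/\eps))$ with the following property. Given $G$, $c$, and $x\in\mathbb{Q}_{\ge0}^E$, one can compute in deterministic polynomial time a vector $z\in\mathbb{Z}_{\ge0}^E$ with
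\[
c(z)\le(1+\eps)\,c(x)\qquad\text{and}\qquad \lambda_z(u,v)\ge\lambda_x(u,v)-C\quad\text{for all }u\neq v.
\]
\end{theorem}

For arbitrary requirements this gives an asymptotic approximation scheme. Let $\sfo$ be the cost of a cheapest forest connecting all pairs with nonzero requirement.

\begin{corollary}\label{cor:aptas}
For every instance and every $\eps\in(0,\frac12]$, one can compute in polynomial time a solution of cost at most $(1+\eps)\cdot\lp+O(\eps^{-3}\log(1/\eps))\cdot\sfo$.
\end{corollary}

If the fractional graph has no small cuts, the same method preserves all cuts, not only the minimum ones.

\begin{theorem}\label{thm:allcuts}
Let $k\ge 2$, and let $x\in\mathbb{Q}_{\ge0}^E$ satisfy $x(\delta(U))\ge k$ for all $\emptyset\ne U\subsetneq V$. Then there is a $z\in\mathbb{Z}_{\ge0}^E$ with $z(\delta(U))\ge x(\delta(U))$ for all $U\subseteq V$ and $c(z)\le\bigl(1+O((\log k/k)^{1/6})\bigr)\,c(x)$.
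\end{theorem}

We do not beat the factor $2$ on all instances. Small requirements are not covered, and the value of $k$ at which our bound falls below $2$ is very large; we made no attempt to reduce it. For uniform requirements our rate is weaker than that of~\cite{HKZ24}. Duplication, however, cannot be avoided. Without it, the integrality gap is at least $\frac43$ for arbitrarily large requirements, and it stays above $1$ even if a small constant fraction of the connectivity may be lost (Appendix~\ref{sec:dup}).

\subsection{Further Related Work}

For uniform requirements, \cite{HKZ24} rounds a fractionally $k$-edge-connected graph to a $(k-10)$-edge-connected one without duplication and without increasing the cost. The additive constant was reduced in~\cite{KS25}, and Fu, Klein, and Koh~\cite{FKK26} round fractional $3$-edge-connectivity to $2$-edge-connectivity. Theorem~\ref{thm:round} is a counterpart of these results for all local connectivities at once. Other recent results below the factor $2$ concern the bidirected cut relaxation for Steiner tree~\cite{BGT24,PT26}, weighted tree augmentation~\cite{TZ25,CDKS26}, and $2$-edge-connected spanning subgraphs with bounded costs~\cite{Bounded26}.

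Our proofs borrow from three sources. Uncrossing and the sparsity of extreme points are as in~\cite{Jain01}. The charging argument of Section~\ref{sec:flatten}, in which a tree must shrink unless it looks like a shortest path at the current scale, follows the idea behind the lightness bounds for spanners of Borradaile, Le, and Wulff-Nilsen~\cite{BLW17} and of Le and Solomon~\cite{LS23}. Section~\ref{sec:reroute} uses a rerouting argument of the kind familiar from linkage theory. It plays a role similar to Mader's theorem on paths whose removal lowers the global edge-connectivity by at most two~\cite{Mader85}, and to the paths that cross a laminar family few times in work on asymmetric TSP~\cite{STV20}.

\section{Outline of our approach}

Iterative rounding fixes the integral part of the solution and rounds the rest. The instance in Appendix~\ref{sec:dup} shows that this cannot give Theorem~\ref{thm:round}. Instead, we first move the fractional solution onto a set of edges of small total cost, and then round every edge up. The two ingredients are described in Sections~\ref{sec:out1} and~\ref{sec:out2}.

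\subsection{Notation and uncrossing}

We may assume that $G$ is connected, and we work with its shortest-path distance $d$. A \emph{weighted graph} on a set $W$ assigns a nonnegative weight $y_e$ to every pair $e$ of distinct elements of $W$. Its cost is $d(y)=\sum_e d(e)y_e$, and $y[S]$ is its restriction to the pairs inside $S$. Moving weight from a pair $uv$ to the edges of a $u$-$v$ walk does not decrease any cut. Since duplication is allowed, an integral weighted graph on $V$ therefore yields a multiset of edges of $G$ with the same cost and no smaller cuts.

A function $h$ on the subsets of a finite set $X$ is \emph{weakly supermodular} if $h(A)=h(X\setminus A)$ and
\[
h(A)+h(B)\le\max\bigl\{h(A\cap B)+h(A\cup B),\ h(A\setminus B)+h(B\setminus A)\bigr\}\qquad\text{for all }A,B\subseteq X.
\]
For any nonnegative numbers assigned to pairs, the largest number on a pair separated by $U$ (or $0$ if there is none) is a weakly supermodular function of $U$. Subtracting the cut function of a weighted graph preserves this property~\cite{GGPSTW94,Jain01}. The next two lemmas are standard. We write $\chi^{U}$ for the incidence vector of $\delta(U)$.

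\begin{lemma}\label{lem:uncross}
Let $h$ be weakly supermodular and let $\pi\ge0$ be weights on the nonempty proper subsets of $X$. Then there are weights $\pi'\geq 0$ on these sets with laminar support and the same sum, such that $\sum_U\pi'_Uh(U)\ge\sum_U\pi_Uh(U)$ and $\sum_U\pi'_U\chi^U\le\sum_U\pi_U\chi^U$.
\end{lemma}
\begin{proof}
Among all $\pi'$ with these properties except laminarity, minimize $\sum_U\pi'_U|U||X\setminus U|$. Suppose $A$ and $B$ are in the support and $A\cap B$, $A\setminus B$, $B\setminus A$, and $X\setminus(A\cup B)$ are all nonempty. Shifting weight from $A,B$ to the pair of sets that attains the maximum above keeps the properties and lowers the objective. So no such $A,B$ exist. Complementing the sets that contain a fixed element makes the support laminar.
\end{proof}

\begin{lemma}\label{lem:sparse}
Let $h$ be weakly supermodular, let $E^*$ be a set of pairs of $X$, and let $p$ be an extreme point of $\{p\in\mathbb{R}_{\ge0}^{E^*}: p(\delta(U))\ge h(U)\text{ for all }\emptyset\neq U\subsetneq X\}$. Then every $B\subseteq X$ contains at most $2|B|$ pairs of the support of $p$.
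\end{lemma}
\begin{proof}
Let $E_B$ be the set of these pairs. Fix all other coordinates and subtract their cut function from $h$. This reduces the claim to the case $E^*=E_B$, where $p$ is strictly positive. The vectors $\chi^U$ of the tight sets then generate a full-dimensional cone in $\mathbb{R}^{E_B}$. If $\pi$ is supported on tight sets and $\pi'$ is given by Lemma~\ref{lem:uncross}, then
\[
\textstyle\sum\pi'_U\,p(\delta(U))\ \ge\ \sum\pi'_Uh(U)\ \ge\ \sum\pi_Uh(U)\ =\ \sum\pi_U\,p(\delta(U)).
\]
As $p>0$, this forces $\sum\pi'_U\chi^U=\sum\pi_U\chi^U$ on $E_B$. The cone is thus covered by the spans of finitely many laminar families, so one of them spans $\mathbb{R}^{E_B}$. The sets of a basis have distinct nonempty intersections with $B$. These intersections form a laminar family, so there are at most $2|B|$ of them.
\end{proof}

\subsection{Rounding at the price of a few spanning trees}\label{sec:out1}

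Our first ingredient loses no connectivity, but it pays for a constant number of copies of a minimum spanning tree. We write $\mst(W)$ for the cost of such a tree on $W$ with respect to $d$.

\begin{theorem}\label{thm:tree}
Let $\eps\in(0,\frac12]$ and let $y$ be a rational weighted graph on $W\subseteq V$. One can compute in polynomial time an integral weighted graph $z$ on $W$ with $\lambda_z(u,v)\ge\lambda_y(u,v)$ for all distinct $u,v\in W$ and
\[
d(z)\le(1+\eps)\,d(y)+O\bigl(\eps^{-2}\log(1/\eps)\bigr)\cdot\mst(W).
\]
\end{theorem}

To see the idea, consider the edges of length about $\ell$. We can move their endpoints to $O(1+\mst(W)/(\eps\ell))$ marked points at little cost. By Lemma~\ref{lem:sparse}, a linear number of edges among these points suffices, and rounding them up costs $O(\mst(W)/\eps)$. Doing this for every scale $\ell$ would lose a factor $\log n$.

To avoid this loss, we place the marks on a tree that changes with the scale. An edge that is not much shorter than the tree path between its endpoints is moved onto that path. Every other edge is a \emph{shortcut}. If many marks are incident to shortcuts, then the tree can be made much shorter while staying close to all vertices, and we pass the shorter tree on to the larger scales. The cost of rounding is charged to this decrease in length, and the charges telescope.

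\subsection{Making the trees cheap}\label{sec:out2}

A tree spanning all vertices can be far more expensive than the fractional solution. We can only afford to connect vertices that are highly connected in $x$. We therefore have to treat groups of such vertices separately, although the paths of one group may run through the edges of another. Our second ingredient shows that the cost of $x$ can nevertheless be divided among the groups.

\begin{lemma}\label{lem:decomp}
Let $x$ be a rational weighted graph on $V$ and let $K$ be a positive integer. There are a partition $S_1,\dots,S_t$ of $V$ and weighted graphs $y_i$ on $S_i$ such that
\begin{enumerate}[(a)]\itemsep0pt
\item $\sum_i d(y_i)\le d(x)$;
\item for distinct $u,v\in S_i$, we have $\lambda_x(u,v)\ge\frac K2$ and $\lambda_{y_i}(u,v)\ge\lambda_x(u,v)-\frac{3K}2$;
\item for $u,v$ in different parts, we have $\lambda_x(u,v)<K$.
\end{enumerate}
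\end{lemma}

We repeatedly remove a minimal set $S$ with a small cut, and give the rest of the graph the paths through $S$ that it needs. These paths have small total value. But a single path may cross a cut inside $S$ many times, and so destroy much of the connectivity there. We show that the paths can always be chosen to do little harm to all pairs simultaneously (Lemma~\ref{lem:removal}).

\section{Constructing the integral solution}

We now derive the main results from Theorem~\ref{thm:tree} and Lemma~\ref{lem:decomp}. The latter is used only in the analysis. We use the algorithm of~\cite{AKR95,GW95}, which finds a Steiner forest of cost at most twice the value of its cut relaxation.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
View $x$ as a weighted graph on $V$, so that $d(x)\le c(x)$. Let $L=O(\eps^{-2}\log(1/\eps))$ be the coefficient of $\mst(W)$ in Theorem~\ref{thm:tree} for the parameter $\eps/2$. Let $K$ be the smallest even integer that is at least $8L/\eps$, and let $C=3K/2$. The algorithm has three steps.
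\begin{enumerate}\itemsep0pt
\item Compute a forest $F$ that connects all pairs with $\lambda_x(u,v)\ge K/2$. The vector $\frac2Kx$ is feasible for the cut relaxation of this Steiner forest instance, so $d(F)\le 4d(x)/K$.
\item For the vertex set $W$ of each component of $(V,F)$, compute a cheapest weighted graph $y_W$ on $W$ with $\lambda_{y_W}(u,v)\ge\lambda_x(u,v)-C$ for all distinct $u,v\in W$. This is a linear program.
\item Round each $y_W$ by Theorem~\ref{thm:tree} with parameter $\eps/2$, and return the sum $z$ of the results.
\end{enumerate}
Pairs in different components have $\lambda_x(u,v)<K/2$. Hence $\lambda_z(u,v)\ge\lambda_x(u,v)-C$ for all pairs.

Consider the partition from Lemma~\ref{lem:decomp}. By (b), each part lies in one component. By (b) and (c), the sum of the $y_i$ over the parts contained in $W$ is feasible in Step~2. So (a) gives $\sum_W d(y_W)\le d(x)$. Since also $\sum_W\mst(W)\le d(F)$, we obtain
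\[
d(z)\ \le\ \bigl(1+\tfrac\eps2\bigr)d(x)+L\cdot\tfrac{4}{K}\,d(x)\ \le\ (1+\eps)\,c(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:aptas}]
Let $x$ be an optimum solution of~\eqref{eq:cut}. For the corollary, round $x$ by Theorem~\ref{thm:round} and add $C$ copies of a $2$-approximate Steiner forest for the pairs with nonzero requirement.

For the theorem, round $(1+C/k)x$. A pair with $r(u,v)\ge k$ gets connectivity at least $(1+C/k)\,r(u,v)-C\ge r(u,v)$. The cost is at most $(1+\eps)(1+C/k)\cdot\lp$, and we choose $\eps=\min\{\frac12,(\log k/k)^{1/4}\}$.
\end{proof}

\section{Decomposing the fractional solution (Proof of Lemma~\ref{lem:decomp})}

\subsection{Rerouting inside one set}\label{sec:reroute}

A \emph{trail} is a walk that repeats no edge.

\begin{lemma}\label{lem:reroute}
Let $H$ be a multigraph, and let $\mathcal P$ be a collection of $p$ edge-disjoint trails in $H$. Let $U\subseteq V(H)$, and suppose that $H$ has $q$ edge-disjoint paths from some $u\in U$ to some $v\notin U$. Then there is a collection $\mathcal P'$ of edge-disjoint trails with the same endpoints as those in $\mathcal P$ such that
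\begin{enumerate}[(i)]\itemsep0pt
\item every edge used by $\mathcal P'$ is used by $\mathcal P$ or has both endpoints in $U$;
\item at least $q-2p$ edges of $\delta(U)$ are not used by $\mathcal P'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q_1,\dots,Q_q$ be the initial parts of the $u$-$v$ paths, each up to and including its first edge in $\delta(U)$. Two consecutive edges of a trail form a \emph{turn} unless they are consecutive edges of one path $Q_i$. Among all collections with the right endpoints that satisfy (i), choose $\mathcal P'$ with the fewest turns.

Call $Q_i$ \emph{hit} if $\mathcal P'$ uses one of its edges. In this case, let $e_i$ be the first such edge on $Q_i$, and let $Q_i'$ be the part of $Q_i$ before $e_i$. The path $Q_i'$ lies in $U$, is unused, and ends at an endpoint $w_i$ of $e_i$. We claim that each trail of $\mathcal P'$ contains at most two of the edges $e_i$. Then at most $2p$ paths are hit, and the last edges of the others give (ii).

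Suppose a trail $P$ contains $e_i,e_j,e_l$ in this order. It visits $w_i$ directly before or after traversing $e_i$. Let $A$ be the trail that follows $P$ up to this visit and then follows $Q_i'$ backwards to $u$. Then $A$ has no more turns than the part of $P$ up to and including $e_i$:
\begin{itemize}\itemsep0pt
\item If the visit comes after $e_i$, then $A$ continues along $Q_i$ and makes no further turn.
\item If it comes before $e_i$, then $A$ may make one new turn at $w_i$. But in this case $P$ turns when it enters $e_i$, because $Q_i'$ is unused. (If $e_i$ is the first edge of $P$, neither trail turns there.)
\end{itemize}
Symmetrically, let $B$ follow $Q_l'$ from $u$ to $w_l$ and then follow $P$ to its end. It has no more turns than the part of $P$ from $e_l$ on.

Joining $A$ and $B$ at $u$ creates at most one more turn. The trail $P$ turns at least once between $e_i$ and $e_j$, and at least once between $e_j$ and $e_l$. Replacing $P$ by $AB$ therefore keeps (i) and edge-disjointness and reduces the number of turns, a contradiction.
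\end{proof}

\subsection{Removing a multiflow}

Let $y$ be a weighted graph on $S$, and let $(a_j,b_j,\mu_j)_j$ be finitely many \emph{demands}, with $a_j,b_j\in S$ and $\mu_j>0$. A \emph{routing} is a vector $f\le y$ of the form $\sum_j f_j$, where $f_j$ is a nonnegative combination of incidence vectors of $a_j$-$b_j$ paths whose coefficients sum to $\mu_j$. If $a_j=b_j$, the path is empty.

\begin{lemma}\label{lem:removal}
Let $y$ and the $\mu_j$ be rational, and let $\mu=\sum_j\mu_j$. If a routing exists, then there is a routing $f$ with $\lambda_{y-f}(u,v)\ge\lambda_y(u,v)-2\mu$ for all distinct $u,v\in S$.
\end{lemma}
\begin{proof}
Let $g(U)=\max\{\lambda_y(u,v):u\in U,\ v\in S\setminus U\}$. We need a routing with $g(U)-(y-f)(\delta(U))\le2\mu$ for all $\emptyset\ne U\subsetneq S$. Suppose there is none. The routings form a polytope, so the minimax theorem gives a probability distribution $\pi$ on these sets with
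\begin{equation}\label{eq:minimax}
\sum_U\pi_U\bigl(g(U)-(y-f)(\delta(U))\bigr)>2\mu\qquad\text{for every routing }f.
\end{equation}
Since $y-f\ge0$, Lemma~\ref{lem:uncross} lets us assume that the support $\mathcal L$ of $\pi$ is laminar.

Take a routing with rational coefficients, and let $N$ be a common denominator of these coefficients and of $y$. In the multigraph with $Ny_e$ copies of each pair $e$, the routing is a collection of $N\mu$ edge-disjoint paths. Apply Lemma~\ref{lem:reroute} to the sets $U\in\mathcal L$ in order of nonincreasing size, each time with a pair $u,v$ attaining $g(U)$ and with $q=Ng(U)$.

After $U$ is processed, at least $N(g(U)-2\mu)$ edges of $\delta(U)$ are unused. Every later set is contained in $U$ or disjoint from it, so by (i) these edges stay unused. At the end, shorten the trails to paths and divide by $N$. This gives a routing with $(y-f)(\delta(U))\ge g(U)-2\mu$ for all $U\in\mathcal L$, contradicting~\eqref{eq:minimax}.
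\end{proof}

\subsection{Completing the proof of Lemma~\ref{lem:decomp}}

We use the splitting-off theorem of Lov\'asz~\cite{Lovasz76} (see also~\cite{Mader78}). It states that the edges at any vertex $s$ of an Eulerian multigraph can be paired so that replacing each pair $os,so'$ by an edge $oo'$ preserves the edge-connectivity between any two vertices other than $s$. Loops are discarded.

We proceed by induction on $|V|$. Let $S$ be an inclusion-wise minimal nonempty set with $b:=x(\delta(S))<K$. It exists because $V$ is such a set. For $\emptyset\ne A\subsetneq S$, the weight between $A$ and $S\setminus A$ equals
\[
\tfrac12\bigl(x(\delta(A))+x(\delta(S\setminus A))-b\bigr).
\]
By minimality of $S$, this is at least $K/2$. If $u\in A$ and $v\in S\setminus A$, it is also at least $\lambda_x(u,v)-b/2$. Hence
\begin{equation}\label{eq:inner}
\lambda_{x[S]}(u,v)\ \ge\ \max\bigl\{\tfrac K2,\ \lambda_x(u,v)-\tfrac b2\bigr\}\qquad\text{for distinct }u,v\in S.
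\end{equation}
If $S=V$, we take the single part $V$ and $y_1=x$.

Otherwise, choose $N$ so that all entries of $Nx$ are even integers. In the corresponding multigraph, contract $S$ to a vertex and split it off. Dividing by $N$ gives a weighted graph $x'$ on $V\setminus S$ with $\lambda_{x'}(u,v)\ge\lambda_x(u,v)$ for all distinct $u,v\notin S$. The $j$-th split pairs two edges $o_ja_j$ and $b_jo_j'$ with $a_j,b_j\in S$. We record it as a demand $(a_j,b_j,\mu_j)$ with $\mu_j=1/N$. The total demand is $\mu=b/2<K/2$.

By~\eqref{eq:inner}, the $j$-th demand can be routed within the capacities $(2\mu_j/K)\,x[S]$. So all demands can be routed together in $x[S]$. Let $f$ be the routing from Lemma~\ref{lem:removal}, and set $S_1=S$ and $y_1=x[S]-f$. Then $\lambda_{y_1}(u,v)\ge\lambda_x(u,v)-b/2-b$, and together with~\eqref{eq:inner} this proves (b) for $S_1$.

Each new edge $o_jo_j'$ can be replaced by the edge $o_ja_j$, the $a_j$-$b_j$ paths of $f$, and the edge $b_jo_j'$. This routes $x'$ within the capacities $x-y_1$, which has two consequences. First, $d(x')+d(y_1)\le d(x)$ by the triangle inequality. Second, $\lambda_{x'}(u,v)\le\lambda_x(u,v)$, so equality holds for all distinct $u,v\notin S$. Moreover, $\lambda_x(u,v)\le b<K$ for $u\in S$ and $v\notin S$. The induction hypothesis applied to $x'$ now gives the remaining parts. \qed

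\section{Rounding inside one tree (Proof of Theorem~\ref{thm:tree})}

Let $m=|W|$ and $\tau=\mst(W)$. If $\tau=0$, then all distances in $W$ are zero and we return $\lceil y\rceil$. So assume $\tau>0$. Let $\eta$ be the largest power of two with $\eta\le\eps/26$. In particular, $\eta\le\frac18$.

\subsection{Subdividing edges}\label{sec:subdivide}

Let $\theta=\tau/m^2$. We build an unweighted graph $\Gamma$ by joining each pair $uv$ of $W$ by its own path with $\lfloor d(u,v)/\theta\rfloor+1$ edges. Since $d(u,v)\le\tau$, the graph $\Gamma$ has polynomial size. Let $\rho$ be the distance in $\Gamma$. For a subtree $T$ of $\Gamma$, let $\rho_T$ be the distance in $T$ and let $|T|$ be its number of edges. The paths that correspond to a minimum spanning tree of $W$ form a subtree $T_0$ that contains $W$ and has $|T_0|\le 2m^2$.

Write $y=w+y'$ with $w=\lfloor y\rfloor$. All entries of $y'$ are below $1$, so
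\begin{equation}\label{eq:disc}
\theta\cdot\rho(y')\ \le\ d(y')+\tau/2,
\end{equation}
where $\rho(y')=\sum_e\rho(e)y'_e$. For $U\subseteq V(\Gamma)$, let $g(U)$ be the largest value $\lambda_y(u,v)$ over the pairs of $W$ that $U$ separates, or $0$ if there is no such pair. Call a weighted graph $p$ on $V(\Gamma)$ \emph{feasible} if $(w+p)(\delta(U))\ge g(U)$ for all $U$. The graph $y'$ is feasible.

An integral feasible $p$ gives a solution $z$ on $W$ as follows. Move the weight of each pair onto a shortest path in $\Gamma$. Let $z_{uv}$ be $w_{uv}$ plus the smallest resulting weight on the path that represents $uv$. Then
\begin{equation}\label{eq:back}
d(z)\ \le\ d(w)+\theta\cdot\rho(p).
\end{equation}
Every cut of $W$ extends to a cut of $\Gamma$ that contains just a lightest edge of each crossing path. Thus $z(\delta(U))$ is at least the value of $w+p$ on this extension, and so $\lambda_z(u,v)\ge\lambda_y(u,v)$ for all pairs. It remains to find a cheap integral feasible $p$.

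\subsection{Shortening a tree}\label{sec:flatten}

\begin{lemma}\label{lem:flatten}
Let $T$ be a subtree of $\Gamma$, let $\ell\ge1/\eta$ be a power of two, and let $\sigma=\eta\ell$. One can compute in polynomial time a set $M\subseteq V(T)$ of \emph{marks} and a subtree $T'$ of $\Gamma$ such that the following holds for $\Delta=|T|-|T'|$.
\begin{enumerate}[(a)]\itemsep0pt
\item Every vertex of $T$ is within $\rho_T$-distance $2\sigma$ of a mark, and within $\rho_T$-distance $4\ell$ of a vertex of $T'$.
\item $|E(T')\setminus E(T)|\le2\Delta/\eta$. In particular, $\Delta\ge0$.
\item Call a pair of marks $u,v$ a \emph{shortcut} if $\rho(u,v)\le2\ell$ and $\rho_T(u,v)>\rho(u,v)+\sigma$. At most $39\Delta/(\eta^2\ell)$ marks belong to a shortcut.
\end{enumerate}
\end{lemma}
\begin{proof}
We prune $T$, place the marks, and then use some of the shortcuts to shorten the tree.

\smallskip\noindent\emph{Pruning.}
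Perform $\sigma$ rounds, each of which deletes all current leaves. If the current tree has at most two vertices, keep one vertex instead. Let $T^\circ$ be the result. Every vertex of $T$ is within $\rho_T$-distance $\sigma$ of $T^\circ$. If $T^\circ$ is a single vertex, take it as the only mark and set $T'=T^\circ$.

Otherwise $T^\circ$ has $t\ge2$ leaves. A round does not increase the number of leaves, so each round deleted at least $t$ edges. Hence $|T|-|T^\circ|\ge\sigma t$.

\smallskip\noindent\emph{Marks.}
The tree $T^\circ$ consists of at most $2t$ \emph{threads}, which are the maximal paths whose inner vertices have degree two. On each thread, mark both ends and all vertices whose distance from one chosen end is a multiple of $\sigma$. This gives the first part of (a).

A mark is \emph{regular} if it is at distance more than $3\ell$ from both ends of its thread. At most $4t(3/\eta+2)\le13t/\eta$ marks are not regular. The \emph{zone} $Z(u)$ of a regular mark $u$ is the set of vertices of $T^\circ$ at distance at most $3\ell$ from $u$ in $T^\circ$. It forms a path, and all its vertices have degree two in $T^\circ$.

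\smallskip\noindent\emph{Choosing independent shortcuts.}
Let $R$ be the set of regular marks that belong to a shortcut. For each $u\in R$, fix a shortcut $\{u,v(u)\}$. Draw an arc from $u$ to another mark $u'\in R$ if $Z(u')$ intersects $Z(u)\cup\{v(u)\}$. Each $u$ has at most $12/\eta+6/\eta+1\le19/\eta$ outgoing arcs. The underlying undirected graph thus has average degree at most $38/\eta$. The greedy algorithm that repeatedly picks a vertex of minimum degree finds an independent set $I\subseteq R$ with $|I|\ge\eta|R|/39$.

\smallskip\noindent\emph{Shortening.}
Starting from $T^\circ$, process the marks $u\in I$ one at a time. Consider the path from $u$ to $v(u)$ in the current tree. If $v(u)\in Z(u)$, delete the edges and inner vertices of this path. Otherwise, delete the edges and inner vertices of its initial part with $3\ell$ edges. In both cases, add a new edge from $u$ to $v(u)$ of length $\rho(u,v(u))$.

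This step deletes only vertices of $Z(u)$, and the new edge touches no other zone of a mark in $I$. By independence, when $u$ is processed, $v(u)$ is therefore still present and $Z(u)$ is still a path of degree-two vertices. So the result is again a tree, and $u$ stays in it until the end. The total length falls by more than $\sigma$ in the first case, and by at least $3\ell-2\ell\ge\sigma$ in the second.

Finally, replace each new edge by a shortest path in $\Gamma$, and let $T'$ be a spanning tree of the resulting connected subgraph. Then
\[
\Delta\ \ge\ \sigma\,(t+|I|).
\]
Every deleted vertex of $T^\circ$ is within $\rho_T$-distance $3\ell$ of a mark in $I$, which completes (a). At most $2\ell|I|\le2\Delta/\eta$ edges were added, which gives (b). The number of marks that belong to a shortcut is at most $13t/\eta+39|I|/\eta\le39\Delta/(\eta\sigma)$, which gives (c).
\end{proof}

\subsection{Moving the solution onto trees and shortcuts}\label{sec:move}

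Call a pair $uv$ of $W$ \emph{short} if $\rho(u,v)\le1/(2\eta)$. Every other pair has a \emph{scale}, which is the power of two $\ell$ with $\ell/2<\rho(u,v)\le\ell$. All scales lie between $1/\eta$ and $2m^2+2$.

Let $q=\log_2(8/\eta)$. We apply Lemma~\ref{lem:flatten} once for each power of two $\ell$ in this range, in increasing order, to a tree $T_\ell$. For the $q$ smallest values we use $T_\ell=T_0$. For the others, $T_\ell$ is the tree $T'$ produced at scale $\ell/2^q=\eta\ell/8$. Let $\Delta_\ell$ be the decrease at scale $\ell$, and let $B_\ell$ be the set of marks that belong to a shortcut at scale $\ell$. Let $H$ be the union of $T_0$ and all the trees produced.

The scales form $q$ chains, and the decreases telescope along each chain. Hence $\sum_\ell\Delta_\ell\le q|T_0|\le 2qm^2$. Parts (b) and (c) of Lemma~\ref{lem:flatten} give
\begin{equation}\label{eq:light}
|E(H)|=O(qm^2/\eta)\qquad\text{and}\qquad\sum_\ell\ell\,|B_\ell|=O(qm^2/\eta^2).
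\end{equation}
Let $E^*$ consist of the edges of $H$, the short pairs, and the shortcuts of all scales.

\begin{lemma}\label{lem:move}
There is a weighted graph $p^0$ supported on $E^*$ with $p^0(\delta(U))\ge y'(\delta(U))$ for all $U\subseteq V(\Gamma)$ and $\rho(p^0)\le(1+26\eta)\,\rho(y')$.
\end{lemma}
\begin{proof}
We first show that every vertex of $W$ has a path in $H$ of length at most $\eta\ell$ to $T_\ell$. This is clear if $T_\ell=T_0$. Otherwise, let $\ell_0=\eta\ell/8$. By induction and Lemma~\ref{lem:flatten}(a), there is such a path of length at most $\eta\ell_0+4\ell_0\le\eta\ell$.

The weight on short pairs stays where it is. Let $uv$ be a pair of scale $\ell$, and let $\sigma=\eta\ell$. There are paths in $H$ of length at most $3\sigma$ from $u$ and $v$ to marks $u'$ and $v'$ of this scale. Hence $\rho(u',v')\le\rho(u,v)+6\sigma\le2\ell$.

If $u'v'$ is a shortcut, move the weight of $uv$ onto these two paths and the pair $u'v'$. Otherwise, move it onto these two paths and the $u'$-$v'$ path in $T_\ell$, which has length at most $\rho(u',v')+\sigma$. In both cases the new walk has length at most $\rho(u,v)+13\sigma\le(1+26\eta)\,\rho(u,v)$.
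\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:tree}}

The feasible weighted graphs supported on $E^*$ form a polyhedron, which we can separate over by minimum cut computations. Compute an extreme point $p$ that minimizes $\rho(p)$. By Lemma~\ref{lem:move}, $\rho(p)\le(1+\eps)\,\rho(y')$.

The function $U\mapsto g(U)-w(\delta(U))$ is weakly supermodular. By Lemma~\ref{lem:sparse}, the support of $p$ contains at most $2|B_\ell|$ shortcuts of scale $\ell$, and each has length at most $2\ell$. The short pairs have total length at most $m^2/(4\eta)$. So by~\eqref{eq:light}, rounding up increases the cost by
\[
\rho(\lceil p\rceil)-\rho(p)\ \le\ |E(H)|+\frac{m^2}{4\eta}+\sum_\ell4\ell\,|B_\ell|\ =\ O(qm^2/\eta^2).
\]
Let $z$ be obtained from $\lceil p\rceil$ as in Section~\ref{sec:subdivide}. By~\eqref{eq:disc}, \eqref{eq:back}, and $\theta m^2=\tau$,
\[
d(z)\ \le\ d(w)+(1+\eps)\bigl(d(y')+\tau/2\bigr)+O(q\tau/\eta^2)\ \le\ (1+\eps)\,d(y)+O\bigl(\eps^{-2}\log(1/\eps)\bigr)\cdot\tau .
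\]
This proves Theorem~\ref{thm:tree}, and with it Theorem~\ref{thm:round} and Theorem~\ref{thm:main}. \qed

\subsection{Preserving all cuts}

We used the special form of $g$ only to make the set of shortcuts sparse. A cut sparsifier does this for all cuts. By the theorem of Batson, Spielman, and Srivastava~\cite{BSS12}, every weighted graph on $b$ vertices has a reweighted subgraph with $O(b/\eta^2)$ edges in which each cut has between $1$ and $1+\eta$ times its original value.

\begin{proof}[Proof of Theorem~\ref{thm:allcuts}]
Run the construction with $W=V$ and $y=x$ up to Lemma~\ref{lem:move}. Let $p_\ell$ be the weight that the pairs of scale $\ell$ place directly on shortcuts. Divide these shortcuts into $O(1/\eta)$ groups, within each of which the lengths differ by at most $\eta\ell$. Replace each group by its sparsifier on the vertex set $B_\ell$. No cut decreases.

Summing over the singleton cuts shows that the total weight of a group grows by a factor of at most $1+\eta$. Its new cost is therefore at most $1+\eta$ times the sum of its old cost and $\eta\ell$ times its old weight. Each unit of weight in $p_\ell$ comes from a pair of length more than $\ell/2$. So the resulting graph $p$ has $\rho(p)\le(1+O(\eta))\,\rho(y')$.

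The graph $p$ uses $O(|B_\ell|/\eta^3)$ shortcuts of scale $\ell$. By~\eqref{eq:light}, rounding it up costs $O(qm^2/\eta^5)$. Converting $\lceil p\rceil$ as in Section~\ref{sec:subdivide} gives an integral $z$ with $z(\delta(U))\ge x(\delta(U))$ for all $U$ and
\[
d(z)\ \le\ (1+O(\eps))\,c(x)+O\bigl(\eps^{-5}\log(1/\eps)\bigr)\cdot\mst(V).
\]
The vector $x/k$ is feasible for the cut relaxation of the spanning tree problem, so $\mst(V)\le2c(x)/k$. We choose $\eps=\min\{\frac12,(\log k/k)^{1/6}\}$.
\end{proof}

\appendix
\section{Necessity of edge duplication}\label{sec:dup}

Take three terminals $t_1,t_2,t_3$ with pairwise requirement $2m$, and $m$ disjoint gadgets. A gadget has a center and three leaves $v_1,v_2,v_3$. Each $v_i$ is joined to the center by one edge of cost $0$, and to $t_i$ by two parallel edges of cost $0$. Any two leaves of the gadget are joined by a \emph{link} of cost $1$.

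Let $x$ be $1$ on the edges of cost $0$ and $\frac12$ on the links. Each gadget carries two units of flow between any two terminals. So $x$ is feasible, and its cost is $\frac32m$.

Now consider a subgraph, without duplicated edges, in which the terminals are pairwise $(1-\delta)2m$-edge-connected. Call a leaf \emph{covered} if it is incident to a chosen link. Suppose that $a_i$ of the $m$ leaves adjacent to $t_i$ are covered. The set consisting of $t_i$ and its uncovered neighbors is left by at most $2a_i+(m-a_i)$ edges. Hence $a_i\ge(1-2\delta)m$ for each $i$. A gadget with $j$ chosen links has at most $j+1$ covered leaves. The subgraph therefore costs at least
\[
3(1-2\delta)m-m\ =\ (2-6\delta)m.
\]
For $\delta=0$ this gives a gap of $\frac43$ for every $m$, and the gap exceeds $1$ for every $\delta<\frac1{12}$. Thus Theorem~\ref{thm:main} is false without duplication, and one cannot require $z\le\lceil x\rceil$ in Theorem~\ref{thm:round}.

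\end{document}
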